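\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\fr}{{\mathfrak f}}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\td}{\mathrm{d}}

\begin{document}

\title[Huygens' principle and the geodesic flow]
{On Huygens' principle and the integrability of the geodesic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a second order hyperbolic operator on a simply connected
analytic Lorentzian manifold satisfies Huygens' principle, then the null
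geodesic flow is completely integrable, in the noncommutative sense, by
integrals rational in the momenta. The dimension is any even number $d\geq4$,
and nothing is assumed about the curvature or the lower order terms. The result
also holds for the Dirac and Maxwell equations. As a corollary, the geodesic
flow of a simply connected analytic Riemannian manifold is integrable as soon
as one Schr\"odinger operator on it has a finite heat kernel expansion. The
proof combines wave functions, Dupin hypersurfaces and differential Galois
theory.
\end{abstract}

\maketitle

\section{Introduction and examples}

Consider the operator $L=\Delta+u(x)$ on an $n$-dimensional Riemannian manifold
$\Sigma$. Near the diagonal its heat kernel has the expansion
\begin{equation}\label{1.1}
H(x,y,t)\sim\frac{e^{-\mathrm{dist}(x,y)^2/4t}}{(4\pi t)^{n/2}}
\sum_{j=0}^{\infty}H_j(x,y)t^j\quad\text{as }t\to0+,
\end{equation}
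where Hadamard's coefficients $H_j$ are found recursively by integration along
geodesics. Only for exceptional operators is the series finite. By Hadamard's
criterion \cite{Had,Gu2}, this happens exactly when the wave operator
\begin{equation}\label{1.2}
\pd_s^2-L-\Delta_{\R^l}\quad\text{on }\R\times\Sigma\times\R^l
\end{equation}
satisfies Huygens' principle for all large $l$ with $n+l$ odd.

More generally, let $(M,g)$ be a Lorentzian manifold of even dimension
$d\geq4$, and let
\begin{equation}\label{1.3}
P=\sum g^{ij}(x)\pd_i\pd_j+\text{lower order terms}
\end{equation}
act on functions or on sections of a vector bundle. Denote by $E$ the
difference of its local retarded and advanced fundamental solutions. One says
that $P$ satisfies \emph{Huygens' principle} if, near the diagonal, the kernel
$E(x,y)$ is supported on the pairs of points joined by a null geodesic.
Hadamard's problem is to describe these operators.

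The known examples are tied to integrable systems. The potentials of Lagnese
and Stellmacher \cite{LS} are the decaying rational solutions of the
Korteweg--de Vries hierarchy. Iliev \cite{I1} expressed the one-dimensional
coefficients $H_j$ through the product of the wave function and the adjoint
wave function of this hierarchy, and in \cite{I2} he used the formula to
characterize the finite expansions. In several variables there are the
Calogero--Moser potentials of Berest and Veselov \cite{BV} and the locus
potentials of Chalykh, Feigin and Veselov \cite{CFV}. Curved examples include
G\"unther's plane waves \cite{Gu1} and the symmetric spaces with even
multiplicities, see \cite{CV}. This link is the theme of the surveys
\cite{BV,Be}. The published converse statements known to us concern special
classes, such as a flat metric with rational Hadamard's coefficients
\cite{CFV}, or four-dimensional metrics with restricted curvature
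\cite{McL,Gu2}.

We show here that the light rays of \emph{every} Huygens operator with an
analytic metric form an integrable system. To say what this means, put
$$h=\tfrac12\sum g^{ij}(x)\xi_i\xi_j,\qquad
\cC=\{(x,\xi)\in T^*M:\ \xi\neq0,\ h=0\},$$
and call the trajectories of $h$ on $\cC$ \emph{rays}. A \emph{rational
integral} is a function on $\cC$ which is constant on rays and which, over a
neighborhood of each point of $M$, is a quotient of two polynomials in $\xi$
with coefficients analytic in $x$. Functionally independent integrals
$F_1,\dots,F_m$ form a \emph{complete system} if their regular level sets in
$\cC$ are isotropic for the symplectic form $\Omega$ of $T^*M$, that is, if
\begin{equation}\label{1.4}
\Omega\wedge dF_1\wedge\dots\wedge dF_m=0\quad\text{on }\cC.
\end{equation}
This is complete integrability in the noncommutative sense of \cite{MF}. It
forces $m\geq d-1$. The case $m=d-1$ is Liouville's, and for larger $m$ the
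system is superintegrable. For a Riemannian manifold we use the same
definitions with $T^*\Sigma$ in place of $\cC$. The requirement that the
integrals be rational makes the condition restrictive even locally.

Theorem \ref{T} states that a complete system of rational integrals exists
whenever $M$ is analytic, simply connected and carries a Huygens operator.
Corollary \ref{Cheat} gives the same conclusion for $\Sigma$ when \eqref{1.1}
is finite. These results restrict the metric only. They do not classify the
lower order terms, and we do not claim that the integrals can be taken
polynomial.

Two examples show what to expect. For the plane wave metric
$2\,dp\,dq-\sum a_{ij}(p)dx^idx^j$ the $2d-3$ functions
$$\xi_q,\qquad \xi_i,\qquad x^i\xi_q+\sum_j\xi_j\int a^{ij}(p)\,dp$$
form a complete system. On $S^3\times S^3$ the expansion for $\Delta-2$ has a
single term, and the angular momenta form a complete system. Their level sets
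are two-dimensional tori, swept out by the flows of the lengths $|\zeta_1|$,
$|\zeta_2|$ of the two components of the momentum $\zeta$. Observe that
$$\chi=c_1|\zeta_1|+c_2|\zeta_2|+c_3|\zeta|$$
is the support function of a tube around $S^2\times S^2\subset\R^6$. This tube
is a \emph{Dupin hypersurface}: each principal curvature is constant along its
own principal directions.

The last observation is the key to the general case. Huygens' principle says
that one coefficient in a stationary phase expansion vanishes. In one variable
the first such coefficient is a multiple of
$$\frac{5(f''')^2}{24(f'')^3}-\frac{f''''}{8(f'')^2},$$
and clearing the denominators gives $f'''=0$ wherever $f''=0$. We will see that
this becomes the Dupin condition for the Hamiltonians of the Galois symmetries
of the flow. Dupin hypersurfaces are algebraic, so these Hamiltonians are
themselves invariant under the symmetries. Hence they commute, and this is
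\eqref{1.4}.

Several of the ideas come from earlier work. Our starting point is an analog of
the formula in \cite{I1}, in which the points $x$ and $y$ are separated. A
similar separation along geodesics was used for harmonic manifolds in
\cite{Ni}. Friedlander \cite{Fr} found the cyclides of Dupin as fronts of
simple progressing waves in flat space, and Agranovsky \cite{Ag} studied
hypersurfaces with finite stationary phase expansions. The symmetries are those
of Malgrange's pseudogroup \cite{Ma}, described by differential invariants as
in \cite{CW}. The theorem of Morales-Ruiz, Ramis and Sim\'o \cite{MRS} goes in
the opposite direction, from integrability to commutativity.

Section 2 draws the consequences of Huygens' principle along a single ray.
Section 3 constructs the symmetries for an arbitrary analytic metric. In
Section 4 we put the two together and derive the corollaries.

\section{Wave functions and Dupin hypersurfaces}

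From now on $M$ is connected, $d=2c+2$, the metric is real analytic, and the
lower order coefficients of $P$ are smooth, real or complex. We work in a small
coordinate ball $U$, with coordinates $x=(s,x')$ such that the slices
$s=\mathrm{const}$ are spacelike. Write $\xi=(\xi_0,\xi')$. One half $\cC_+$ of
the cone over $U$ is given by $\xi_0=\mu(x,\xi')$, where $\mu$ is homogeneous
of degree one in $\xi'\neq0$. We label a ray in $\cC_+$ by the value $(z,k)$ of
$(x',\xi')$ at $s=0$.

Let $\phi(x,k)$ solve $\pd_s\phi=\mu(x,\pd_{x'}\phi)$ with
$\phi|_{s=0}=x'\cdot k$. The ray $(z,k)$ is given by $\pd_k\phi=z$,
$\xi=\pd_x\phi$. Thus the rays through a point $x$ form the conic Lagrangian
manifold
\begin{equation}\label{2.1}
S_x=\{(z,k):\ z=\pd_k\phi(x,k)\}
\end{equation}
with generating function $k\cdot z=\phi(x,k)$.

We recall the standard description of $E$ modulo smooth kernels
\cite{Lax,DH}. We have $E\equiv E^++E^-$, where $PE^\pm\equiv0$ and $E^\pm$ are
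Fourier integral operators relating points of the same ray in one of the two
halves of $\cC$. As a function of $y$, the kernel $E((0,z),y)$ solves the
Cauchy problem for the transpose of $P$, with data $0$ and a nonzero scalar
multiple of $\delta(y'-z)$. Lax's construction therefore gives
$$E^+((0,z),y)\equiv\int e^{iz\cdot k}\Psi^*(y,k)\,dk,\qquad
\Psi^*\sim e^{-i\phi(y,k)}\sum_{j\geq0}b_j(y,k).$$
The same construction gives a formal solution
$\Psi\sim e^{i\phi(x,k)}\sum_{j\geq0}a_j(x,k)$ of $P\Psi=0$ equal to
$e^{ix'\cdot k}\,\mathrm{Id}$ at $s=0$. The matrices $a_j$ and $b_j$ are
homogeneous in $k$ of degrees $-j$ and $-1-j$, and $a_0$, $b_0$ are invertible.
A solution with wave front set in $\cC_+$ is determined, modulo smooth
functions, by its restriction to $s=0$. Consequently
\begin{equation}\label{2.2}
E^+(x,y)\equiv\int\Psi(x,k)\Psi^*(y,k)\,dk.
\end{equation}

Fix a ray $\gamma$ and let $x(s)$ be its projection to $U$. After a linear
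change of $x'$ we can write $k=\lambda(1,\omega)$ near $\gamma$, with
$\lambda>0$ and $\omega\in\R^{2c}$. Let $\omega_0$ correspond to $\gamma$. We
regard $\phi$, $a_j$, $b_j$ as functions of $\omega$ by setting $\lambda=1$,
and we put
$$f=\phi(x,\cdot)-\phi(y,\cdot),\qquad
A_j=\sum_{p+q=j}a_p(x,\cdot)b_q(y,\cdot).$$
If $x=x(s)$ and $y=x(s')$, then $f$ and $df$ vanish at $\omega_0$. The Hessian
$f''$ at $\omega_0$ is $s-s'$ times a matrix close to the definite matrix
$\pd_\omega^2\mu$, so it is invertible for $s\neq s'$.

The coefficients in the stationary phase formula
\cite[Theorem 7.7.5]{Ho} are
\begin{equation}\label{2.3}
\cL_j(f;A)=\sum_{p=0}^{2j}\frac{i^{-j}(-2)^{-j-p}}{p!\,(j+p)!}
\big\langle (f'')^{-1}\pd_\omega,\pd_\omega\big\rangle^{j+p}
(\tilde f^{\,p}A)(\omega_0),
\end{equation}
where $\tilde f$ is $f$ minus its second Taylor polynomial at $\omega_0$. They
involve derivatives of order at most $2j+2$, and
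$\cL_j(\ep f;A)=\ep^{-j}\cL_j(f;A)$.

\begin{Lemma}\label{Lid}
If $P$ satisfies Huygens' principle, then for $x=x(s)$ and $y=x(s')$ with
$s\neq s'$ we have
\begin{equation}\label{2.4}
\sum_{j=0}^{c}\cL_{c-j}(f;A_j)=0.
\end{equation}
\end{Lemma}

\begin{proof}
For $(x,y)$ near the given pair, only directions $k$ near that of $\gamma$
contribute to the singularity of \eqref{2.2}. Since
$dk=\lambda^{2c}d\lambda\,d\omega$, stationary phase in $\omega$ yields
$$E^+(x,y)\equiv\int_1^\infty e^{i\lambda\sigma}e(x,y,\lambda)\,d\lambda,
\qquad e\sim\sum_{j\geq0}e_j(x,y)\lambda^{c-1-j}.$$
Here $\sigma(x,y)$ is the critical value of $f$. It is a defining function of
the light cone, and we take it as one of the coordinates. At the given pair,
$e_c$ is a nonzero multiple of the sum in \eqref{2.4}.

Cut off $E$ near this pair and take the Fourier transform in $\sigma$. As the
dual variable $\lambda$ tends to $+\infty$, the contribution of $E^-$ decays
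rapidly, and that of $E^+$ has the expansion
$$2\pi\sum_{p\geq0}\frac{1}{p!}(i\pd_\sigma\pd_\lambda)^pe\,\Big|_{\sigma=0}.$$
Differentiating an integer power of $\lambda$ never produces $\lambda^{-1}$.
So the coefficient of $\lambda^{-1}$ is $2\pi e_c|_{\sigma=0}$. On the other
hand, $E$ is supported on $\sigma=0$, so its transform is a polynomial in
$\lambda$.
\end{proof}

We say that a real function $f$, or its jet, has a \emph{fold} at a point if
$f$ and $df$ vanish there, the kernel of the Hessian is a line $\R v$, and
$\pd_v^3f\neq0$. This property is unaffected by a change of coordinates and by
multiplication by a nonvanishing function.

Put $r=2c+2$ and let $J(s)$ be the $r$-jet of $\phi(x(s),\cdot)$ at $\omega_0$.
Denote by $Z_\gamma$ the Zariski closure of the curve $J(s)$ in the complex
vector space of $r$-jets. All its points have the same $1$-jet. Since $J$ is
analytic, every arc of the curve is Zariski dense in $Z_\gamma$.

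\begin{Lemma}\label{Lfold}
Let $P$ satisfy Huygens' principle. For a dense set of values of $s$, no real
tangent vector to $Z_\gamma$ at $J(s)$ has a fold at $\omega_0$.
\end{Lemma}

\begin{proof}
Let $\hat J(s)$ consist of $J(s)$ and the $r$-jets of $a_j(x(s),\cdot)$ and
$b_j(x(s),\cdot)$ for $j\leq c$. Inside a given interval choose an open
interval $I$ for which the Zariski closure $\hat Z$ of $\hat J(I)$ is minimal.
All subintervals of $I$ give the same closure. Hence $\hat Z$ is irreducible,
and it dominates $Z_\gamma$. By generic smoothness, there is $s\in I$ such that
$\hat Z$ and $Z_\gamma$ are smooth at $\hat J(s)$ and $J(s)$, and the
projection is a submersion at $\hat J(s)$.

For $j\leq c$ the expression $\Pi_j(f;A)=(\det f'')^{3c}\cL_j(f;A)$ is a
polynomial in the jets. By \eqref{2.4}, the polynomial
$\sum_j\Pi_{c-j}(f;A_j)$ vanishes on $\hat J(I)\times\hat J(I)$. Taking the
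closure in one factor at a time, we see that it vanishes on
$\hat Z\times\hat Z$.

Let $Y$ be a real tangent vector to $Z_\gamma$ at $J(s)$. Lift it to the
velocity of an analytic curve $\hat J_\ep$ in $\hat Z$ with
$\hat J_0=\hat J(s)$, and apply the identity to $(\hat J_\ep,\hat J_0)$. Then
$f=\ep Y+O(\ep^2)$. The polynomial $\Pi_j$ is homogeneous in $f$ of degree
$6c^2-j$, so the lowest power of $\ep$ gives
$$\Pi_c(Y;A_0)=0,\qquad A_0=a_0(x(s),\cdot)\,b_0(x(s),\cdot).$$
Suppose that the kernel of $Y''$ is $\R v$. Then $\det Y''=0$, and the adjugate
of $Y''$ is a nonzero multiple of $v\otimes v$. Only the term $p=2c$ of
\eqref{2.3} survives in $\Pi_c$. It is a nonzero multiple of
$\pd_v^{6c}(\tilde Y^{2c}A_0)(\omega_0)$, and therefore of
$(\pd_v^3Y)^{2c}A_0(\omega_0)$. As $A_0(\omega_0)\neq0$, we get $\pd_v^3Y=0$.
\end{proof}

A Dupin hypersurface is called proper if the multiplicities of its principal
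curvatures are constant. We use the theorem of Cecil, Chi and Jensen
\cite{CCJ}, based on an idea of Pinkall: \emph{a connected proper Dupin
hypersurface in a Euclidean space is contained in an algebraic hypersurface}.
In the next lemma, folds are taken on a cross-section of the cone.

\begin{Lemma}\label{Ldupin}
Let $\chi(\xi)$ be real analytic and homogeneous of degree one on a connected
open part of the null cone of a Lorentzian form on $\R^d$.
\begin{enumerate}
\item The existence of a linear function $\ell$ such that $\chi-\ell$ has a
fold at a given point is an open condition on the point, the form and the
$3$-jet of $\chi$.
\item If no function $\chi-\ell$ has a fold anywhere, then $\chi$ is algebraic
over the field of rational functions on the cone.
\end{enumerate}
\end{Lemma}

\begin{proof}
In orthonormal coordinates take the cross-section $\xi=(1,\nu)$ with $|\nu|=1$,
and put $R=\nabla^2\chi+\chi\,\mathrm{Id}$ on the sphere. The linear functions
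with the same $1$-jet as $\chi$ at $\nu_0$ are
$$\ell(\nu)=\nu\cdot\big(\nabla\chi(\nu_0)+\chi(\nu_0)\nu_0\big)
+\rho\,(1-\nu\cdot\nu_0),\qquad\rho\in\R.$$
The Hessian of $\chi-\ell$ at $\nu_0$ is $R-\rho$. Its third derivative along
the great circle with unit tangent $v$ is $\chi'''+\chi'=(\nabla_vR)(v,v)$.
Thus a fold occurs exactly when $R$ has a simple eigenvalue $\rho$, with unit
eigenvector $v$, such that $\pd_v\rho=(\nabla_vR)(v,v)\neq0$. This proves (1).

For (2), pass to a small ball on which the multiplicities of the eigenvalues of
$R$ are constant. The map $y(\nu)=\nabla\chi+(\chi+C)\nu$ has differential
$R+C$. For large $C$ it parametrizes a hypersurface in $\R^{d-1}$ with normal
$\nu$ and principal curvatures $(\rho+C)^{-1}$. A simple principal curvature is
constant along its principal direction by assumption, and a multiple one by the
Codazzi equation. So the hypersurface is proper Dupin, and hence locally
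semialgebraic. Its Gauss map, the inverse map $y(\nu)$ and the function
$\chi=y\cdot\nu-C$ are then locally semialgebraic too. The resulting polynomial
equation for $\chi$ holds everywhere by analyticity.
\end{proof}

\section{Rational integrals and differential Galois theory}

Huygens' principle plays no role in this section. We call a monomial
$\xi^\alpha$ \emph{reduced} if $\alpha_0\leq1$. The reduced monomials form a
basis of the polynomials modulo $h$. They are linearly independent on any open
part of a null cone, because the cone is an irreducible quadric.

\begin{Lemma}\label{Ldep}
Let $f_1,\dots,f_N$ be analytic on a product of balls $B\times O$. If the
functions $f_j(x,\cdot)$ are linearly dependent for all $x$ in a nonempty open
set, then $\sum c_j(x)f_j=0$ for some $c_j$ analytic on $B$ and not all zero.
\end{Lemma}

\begin{proof}
All determinants $\det(f_j(x,o_i))$ with $o_1,\dots,o_N\in O$ vanish on an open
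set, and hence on $B$. So the vectors $(f_j(\cdot,o))_j$, $o\in O$, span a
proper subspace over the quotient field of the analytic functions on $B$.
\end{proof}

The next lemma is modeled on Nomizu's theorem for Killing fields \cite{No}.

\begin{Lemma}\label{Lext}
If $M$ is simply connected, then every rational integral over a connected open
subset of $M$ extends to $M$.
\end{Lemma}

\begin{proof}
Let $F$ be a rational integral over a ball $B_0$ whose closure lies in $U$, and
let $y\in\pd B_0$. Some ray through $y$ is transversal to $\pd B_0$. Transport
along the neighboring rays extends $F$ to a quotient $p/q$ of analytic
functions of $(x,\xi')$ on a product $B\times O$, where $B$ is a ball centered
at $y$. Consider the functions $p\xi^\alpha$ and $q\xi^\alpha$, with
$\xi^\alpha$ reduced and $|\alpha|\leq\delta$. For large $\delta$ they are
linearly dependent for all $x$ in an open part of $B\cap B_0$. By Lemma
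\ref{Ldep}, $p/q$ is a quotient of two polynomials in $\xi$ with coefficients
analytic on $B$. So $F$ extends to $B$.

If two such balls $B$ meet, their intersection is connected and meets $B_0$.
Hence the extensions agree, and $F$ extends to a larger ball. It follows that a
germ at $x$ extends to every ball in $U$ centered at $x$. The sheaf of rational
integrals is therefore locally constant, and the monodromy theorem applies.
\end{proof}

On $\cC_+$ we use the coordinates $s$ and $w=(x',\xi')\in\R^{2d-2}$. Let $\cK$
be the field of quotients of polynomials in $\xi$ with coefficients analytic on
$U$, restricted to $\cC_+$. It is closed under $\pd_s$ and $\pd_w$. The rays
are the trajectories of
$$D=\pd_s+V,\qquad V=\sum V^j\pd_{w^j},\quad V^j\in\cK.$$

A \emph{frame} of order $p$ is the $p$-jet at $0$ of a local diffeomorphism
$u\mapsto w(u)$ of $\R^{2d-2}$. Its coordinates are $w_\alpha=\pd_u^\alpha w(0)$
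for $|\alpha|\leq p$, with $w_0=w$. Put
$\cK_p=\cK(w_\alpha:1\leq|\alpha|\leq p)$, and let
$\td_i\colon\cK_p\to\cK_{p+1}$ be the total derivative in $u_i$. A vector field
$X=\sum X^j\pd_{w^j}$ moves frames by its lift
$$\hat X=\sum_{j,\alpha}(\td^\alpha X^j)\,\pd/\pd w^j_\alpha,$$
which commutes with the $\td_i$. We extend $D$ to $\cK_p$ as $\pd_s+\hat V$ and
denote its field of constants by $\cI_p$. Thus $\cI_0$ consists of rational
integrals, and $\td_i\cI_p\subset\cI_{p+1}$. Let $F_1,\dots,F_m$ be a maximal
functionally independent subset of $\cI_0$.

For algebraic vector fields, the next statement says that Malgrange's
pseudogroup is transitive on the level sets of the rational integrals. Our
field $\cK$ is not finitely generated, so we give a direct proof.

\begin{Lemma}\label{Lgal}
Let $\mathcal G$ be a finite subset of $\cI_r$. For all $(s_0,w_0)$ in a dense
open subset of $\cC_+$ the following holds. Every vector $v$ at $w_0$ with
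$d_wF_1(v)=\dots=d_wF_m(v)=0$ is the value of a local analytic vector field $X$
on the slice $s=s_0$ such that $\hat XG=0$ for all $G\in\mathcal G$.
\end{Lemma}

\begin{proof}
Let $\cD_p$ be the space of operators
$X\mapsto\sum_{|\beta|\leq p}c_{j\beta}\pd_w^\beta X^j$ with
$c_{j\beta}\in\cK$. For $G\in\cK_p$ the operator $\ell_G\colon X\mapsto\hat XG$
belongs to $\cK_p\otimes_{\cK}\cD_p$. Consider the $\cK_p$-span of the $\ell_G$
with $G\in\cI_p$.

The changes of the variable $u$ fixing $0$ act on $\cK_p$ with fixed field
$\cK$, and they commute with all lifts. Acting on the coefficients, they
therefore preserve this span and fix its reduced echelon basis. So the span is
$\cK_p\otimes\Lambda_p$ for a subspace $\Lambda_p\subset\cD_p$. If
$A=\sum c_a\ell_{G_a}\in\Lambda_p$ with $G_a\in\cI_p$, then
$$\sum_j(\td_iw^j)\,\pd_{w^j}\circ A
=\sum_a\big((\td_ic_a)\ell_{G_a}+c_a\ell_{\td_iG_a}\big).$$
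The matrix $(\td_iw^j)$ is invertible, so $\pd_{w^j}\circ A\in\Lambda_{p+1}$.
Thus $\Lambda=\bigcup\Lambda_p$ is a module over $\cK[\pd_w]$.

We claim that
\begin{equation}\label{3.1}
\Lambda\cap\cD_0=\cK\,d_wF_1+\dots+\cK\,d_wF_m.
\end{equation}
Let $A=\sum c_a\ell_{G_a}$ have order zero. The lifts of the fields vanishing
at a point give all tangent vectors to the space of frames at that point. Hence
$\sum c_a\,\pd G_a/\pd w^j_\alpha=0$ for $|\alpha|\geq1$. By the Jacobian
criterion in characteristic zero, $(c_a)$ is a $\cK_p$-linear combination of
gradients $\nabla R(G)$ of polynomials $R=\sum R_\beta Y^\beta$ over $\cK$ with
$R(G)=0$.

Since $DG_a=0$, the space of such relations of bounded degree is stable under
the action of $D$ on the coefficients. The derivative of a vector of its
reduced echelon basis has zeros in all pivot positions, so it vanishes. We may
therefore assume that $R_\beta\in\cI_0$. Applying $\hat X$ to $R(G)=0$ gives
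$$\sum_a\pd_aR(G)\,\ell_{G_a}=-\sum_\beta G^\beta\,d_wR_\beta.$$
Each $d_wR_\beta$ is a combination of the $d_wF_i$, and \eqref{3.1} follows.

Rank the derivatives $\pd^\beta X^j$ first by order and then
lexicographically. A reduced Gr\"obner basis of $\Lambda$ is a finite passive
orthonomic system. By Riquier's theorem \cite[Chapter VIII]{Ri}, near a point
where its coefficients are analytic such a system has an analytic solution with
any prescribed values of the parametric derivatives, all but finitely many of
them zero. We apply this with $s=s_0$ fixed. The only constraints on $X(w_0)$
are the equations of order zero, and $v$ satisfies them by \eqref{3.1}.
Finally, each $\ell_G$ with $G\in\mathcal G$ is a combination of finitely many
derivatives of the basis, so $\hat XG=0$. Only finitely many denominators occur
in this argument, and they are avoided on a dense open set of points
$(s_0,w_0)$.
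\end{proof}

We now choose $\mathcal G$ so that the symmetries respect the varieties
$Z_\gamma$. Once $(s_0,w_0)$ is fixed, we translate $s$ so that $s_0=0$. Points
$w=(z,k)$ of this slice are then identified with rays, as in Section 2.

\begin{Proposition}\label{Psym}
For all $(s_0,w_0)$ in a dense open subset of $\cC_+$, every vector $v$ at
$w_0$ with $d_wF_1(v)=\dots=d_wF_m(v)=0$ is the value of a local analytic
vector field $X$ whose flow $T_\ep$ has the following properties.
\begin{enumerate}
\item It preserves $F_1,\dots,F_m$ and the form $\theta=k\cdot dz$.
\item For almost every ray $\gamma$ near $w_0$, all $s$ in a fixed interval
around $0$, and small $\ep$, the $r$-jet at $\omega_0$ of the generating
function of $T_{-\ep}S_x$ belongs to $Z_\gamma$. Here $x$ is the point of the
ray $T_\ep\gamma$ at time $s$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Since $\mu$ is homogeneous of degree one, transport along rays preserves the
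form $\xi'\cdot dx'$ on the slices. Its components $\xi'\cdot\td_ix'$ in a
frame thus belong to $\cI_1$. Including them and the $F_i$ in $\mathcal G$, we
get (1).

Split $u=(u',u'')$ in the same way as $w=(x',\xi')$, and solve the equation
$x'(u)=x'(0)$ for $u'$ in terms of $u''$. The Taylor coefficients of the
solution up to order $r$ form a vector $\Phi$ with entries in $\cK_r$. Let
$\fr$ be a frame at $\gamma$, close to the frame $u\mapsto w_0+u$, and let
$\Phi(s,\fr)$ be the value of $\Phi$ at time $s$ on the trajectory of $D$
through $\fr$. Then $\Phi(s,\fr)$ is the $r$-jet of $S_{x(s)}$ at $\gamma$,
written in the frame $\fr$. Likewise, $\Phi(s,T_\ep\fr)$ is the $r$-jet of the
manifold $T_{-\ep}S_x$ in (2), written in the same frame $\fr$.

Choose generators $R_1,\dots,R_N$ of the ideal of polynomials $R$ over $\cI_r$
with $R(\Phi)=0$, and include their coefficients in $\mathcal G$. Write
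$R_j^{\fr}$ for the real polynomial obtained by evaluating the coefficients at
$\fr$. They are constant under both flows, so for almost every $\fr$
\begin{equation}\label{3.2}
R_j^{\fr}\big(\Phi(s,T_\ep\fr)\big)=0.
\end{equation}

We show next that for almost every $\fr$ the $R_j^{\fr}$ generate the ideal of
the curve $s\mapsto\Phi(s,\fr)$. For each $\delta$ choose, among the monomials
in $\Phi$ of degree at most $\delta$, a basis of their span over $\cI_r$. Its
Wronskian with respect to $D$ is nonzero, since $\cI_r$ is the field of
constants. Modulo $R_1,\dots,R_N$, every other monomial of degree at most
$\delta$ is a combination of the chosen ones. These statements involve
countably many Wronskians and denominators. For almost every $\fr$ none of them
vanishes identically on the trajectory through $\fr$. For such $\fr$, a real
polynomial is congruent modulo the $R_j^{\fr}$ to a combination of monomials
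which are linearly independent on the curve. If the polynomial vanishes on the
curve, this combination is zero, as required.

By \eqref{3.2}, the point $\Phi(s,T_\ep\fr)$ thus lies in the Zariski closure
of the curve $\Phi(\cdot,\fr)$. For fixed $\fr$, we pass from the jet of a
manifold in the frame $\fr$ to its equation $z=z(k)$, and then to the jet of
$k\cdot z(k)$. This is a rational map, regular at the jets considered. By
homogeneity it carries the curve $\Phi(\cdot,\fr)$ to a fixed multiple of the
curve $J$. Now (2) follows from Fubini's theorem.
\end{proof}

\section{Integrability of the light rays}

We can now state and prove our main result.

\begin{Theorem}\label{T}
Let $(M,g)$ be a simply connected real analytic Lorentzian manifold of even
dimension $d\geq4$. Suppose that some operator \eqref{1.3} with smooth
coefficients satisfies Huygens' principle on a nonempty open subset of $M$.
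Then the null geodesic flow of $M$ has a complete system of rational integrals.
\end{Theorem}

\begin{proof}
Let $F_1,\dots,F_m$ be a maximal functionally independent set of rational
integrals on $M$. By Lemma \ref{Lext}, every local rational integral is
functionally dependent on them. Take the ball $U$ inside the given open set,
and so small that $F_i\in\cK$. Let $(0,w_0)$, $v$ and $X$ be as in Proposition
\ref{Psym}, with the $dF_i$ defined and independent at $(0,w_0)$.

Since $X$ preserves $\theta$, it is the Hamiltonian field of the function
$\chi=\theta(X)$, which is homogeneous of degree one in $k$:
$$X=\pd_k\chi\cdot\pd_z-\pd_z\chi\cdot\pd_k.$$
Extend $\chi$ as a constant along rays. We obtain an analytic integral
$\chi(x,\xi)$ on a neighborhood $B\times O$ of $(0,w_0)$ in $\cC_+$. We will
prove that it is algebraic in $\xi$.

Take a ray $\gamma$ as in Proposition \ref{Psym}(2) and a value $s$ as in Lemma
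\ref{Lfold}, and put $x=x(s)$. For $\rho\in\R$ let $x_\ep$ be the point of
$T_\ep\gamma$ at time $s+\rho\ep$. Its velocity at $\ep=0$ has the form
$v_0+\rho\dot x(s)$. Let $\phi_\ep$ be the generating function of
$T_{-\ep}S_{x_\ep}$. By \eqref{2.1} and the Hamilton--Jacobi equation for
$\chi$,
\begin{equation}\label{4.1}
\frac{d\phi_\ep}{d\ep}\Big|_{\ep=0}
=\langle\xi,v_0+\rho\dot x(s)\rangle-\chi(x,\xi),
\qquad\xi=\pd_x\phi(x,\omega).
\end{equation}
As $\omega$ varies, $\xi$ runs over a cross-section of the null cone at $x$.
The jets of $\phi_\ep$ form a curve in $Z_\gamma$ through $J(s)$. So the
function \eqref{4.1} has zero $1$-jet at $\omega_0$, and by Lemma \ref{Lfold}
it has no fold there.

A linear function of $\xi$ with zero $1$-jet at $\omega_0$ annihilates the
tangent plane of the cone. It is therefore a multiple of
$\langle\xi,\dot x(s)\rangle$. Hence, as $\rho$ varies, \eqref{4.1} involves
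all linear functions with the same $1$-jet as $\chi(x,\cdot)$. We conclude that
$\chi(x,\cdot)-\ell$ has no fold at this point of the cone for any linear
$\ell$. The points obtained from all admissible $\gamma$ and $s$ are dense in
$B\times O$, if this neighborhood is small enough. By Lemma \ref{Ldupin}(1)
there are no folds at all. By Lemma \ref{Ldupin}(2), the function
$\chi(x,\cdot)$ is algebraic for every $x\in B$.

For each $\delta$, consider the set of $x$ for which the functions
$\chi^j\xi^\alpha$, with $\xi^\alpha$ reduced and $j,|\alpha|\leq\delta$, are
linearly dependent. These sets are closed and cover $B$, so one of them has an
interior point. By Lemma \ref{Ldep}, $\chi$ is algebraic over the field $\cK$
of the ball $B$. Let
$$p(\chi)=\chi^N+G_1\chi^{N-1}+\dots+G_N=0$$
be its minimal equation. Applying $D$ and using $D\chi=0$, we get $DG_j=0$.
Thus the $G_j$ are local rational integrals. Since
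$p'(\chi)\,d\chi=-\sum\chi^{N-j}dG_j$ and $p'(\chi)\neq0$, it follows that
\begin{equation}\label{4.2}
d\chi\wedge dF_1\wedge\dots\wedge dF_m=0.
\end{equation}

Let $v'$ be another vector of the slice annihilated by all $dF_i$. Then
\eqref{4.2} gives
$$\Omega(v,v')=\pm\,d\chi(v')=0.$$
The tangent space of the level set at $(0,w_0)$ is spanned by such vectors and
by $D$, which lies in the kernel of $\Omega$ on $\cC$. So this tangent space is
isotropic. We have proved \eqref{1.4} on a dense open subset of $\cC_+$, and it
holds on all of $\cC$ by analytic continuation.
\end{proof}

The proof gives some information about the level sets as well. At a generic
point they are spanned by the rays and by the flows of commuting algebraic
integrals $\chi$. On each null cone these are support functions of Dupin
hypersurfaces, as in the example of $S^3\times S^3$.

For the Dirac and Maxwell equations, Huygens' principle concerns certain
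derivatives of $E$, see \cite{Gu2}. In the first case $P$ is the square of the
Dirac operator $Q$, and the relevant operator is $QE$. In the second case $P$
is the wave operator on $1$-forms, and the relevant operator is $dEd^*$. Both
are covered by the following statement.

\begin{Corollary}
Let $Q_1$, $Q_2$ be differential operators whose principal symbols have a
product that vanishes nowhere on $\cC$. Theorem \ref{T} remains true if we only
assume that the kernel of $Q_1EQ_2$ is supported on the light cone.
\end{Corollary}

\begin{proof}
Apply $Q_1$ to $\Psi$ and the transpose of $Q_2$ to $\Psi^*$. The form of
\eqref{2.2} is preserved, and the order of the amplitude grows by the sum $q$
of the orders of $Q_1$ and $Q_2$. So \eqref{2.4} holds with $c+q$ in place of
$c$. At $s=0$ the original $a_0$ and $b_0$ are nonzero scalars. Hence the new
$A_0(\omega_0)$ is nonzero for $x=y=x(s)$ and small $s$. The proof of Lemma
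\ref{Lfold} now goes through with $r=2(c+q)+2$ and the factor
$(\det f'')^{3(c+q)}$. Huygens' principle was not used anywhere else.
\end{proof}

We end by returning to the heat kernel.

\begin{Corollary}\label{Cheat}
Let $\Sigma$ be a simply connected real analytic Riemannian manifold of any
dimension. Suppose that the expansion \eqref{1.1} is finite for some operator
$L=\Delta+\text{lower order terms}$ with smooth coefficients, scalar or on a
vector bundle. Then the geodesic flow on $T^*\Sigma$ has a complete system of
integrals rational in the momenta.
\end{Corollary}

\begin{proof}
Hadamard's coefficients of the operator \eqref{1.2} are constant multiples of
the $H_j$. So it satisfies Huygens' principle on $M=\R\times\Sigma\times\R^l$
if $n+l+1=2c+2$ and $c$ is large. We have to make the integrals independent of
the added coordinates. Write $\xi=(\xi_0,\zeta,\eta)$, so that
$\xi_0^2=|\zeta|^2+|\eta|^2$ on $\cC$.

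Let $G_1,\dots,G_p$ be a maximal independent set of rational integrals on
$T^*\Sigma$. The proof of Lemma \ref{Lext} applies to $T^*\Sigma$, with all
monomials in place of the reduced ones. Hence every local rational integral on
$T^*\Sigma$ depends on the $G_j$.

In Lemma \ref{Lgal} and Proposition \ref{Psym} we used only that $\cK$ is a
field of meromorphic functions, closed under differentiation, which contains
the momenta and the $V^j$. We may thus replace it by the subfield
$\cK_\Sigma(\eta)[\xi_0]$, where $\cK_\Sigma$ is the field of rational
functions of $\zeta$ with coefficients analytic on a ball in $\Sigma$.
The Hamiltonian field of $h$ acts on $\cK_\Sigma$ as the geodesic field, up to
sign, and annihilates $\eta$ and $\xi_0$. So the constants of the subfield are
generated by $\eta$, $\xi_0$ and the integrals in $\cK_\Sigma$. We can take
$G_1,\dots,G_p,\eta_1,\dots,\eta_l$ for $F_1,\dots,F_m$.

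Now repeat the proof of Theorem \ref{T}. The field $X$ preserves $\eta$ and
$\xi_0$, so its Hamiltonian $\chi$ is invariant under the translations of
$\R\times\R^l$. We can therefore apply Lemma \ref{Ldep} to a ball in $\Sigma$.
It shows that $\chi$ is algebraic over the smaller field, and \eqref{4.2}
follows as before. Thus the level sets
$\R\times\{G=\mathrm{const}\}\times\R^l$ are isotropic, and so are the level
sets of $G_1,\dots,G_p$ in $T^*\Sigma$.
\end{proof}

\end{document}
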